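# Cubics and quartics attain the Davenport–Schinzel bound, and Voronoi diagrams of lines can be superquadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the worst-case number of breakpoints in the lower envelope of $n$ polynomials is $\Theta(n\alpha(n))$ for cubics and $\Theta(n2^{\alpha(n)})$ for quartics, where $\alpha$ is the inverse Ackermann function. For degree six it is $\Omega(n4^{\alpha(n)})$. The result for cubics gives $\Omega(n^2\alpha(n))$ lower bounds for the Euclidean Voronoi diagram of $n$ lines in $\mathbb R^3$, and for the number of changes in the Delaunay triangulation of $n$ points moving with constant velocities. The previous lower bounds for both problems were quadratic.

## 1. Introduction

### Previous results

Let $E_s(n)$ be the maximum number of breakpoints of the lower envelope (pointwise minimum) of $n$ real polynomials of degree at most $s$. Estimating $E_s(n)$ is the case $f^{(s+1)}=0$ of the problem on differential equations posed by Davenport and Schinzel in 1965 [5]. It is also basic to the geometry of moving points [4].

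We have $E_s(n)<\lambda_s(n)$, where $\lambda_s(n)$ is the maximum length of a Davenport–Schinzel sequence of order $s$ on $n$ symbols. This function is linear for $s\le2$. By Hart and Sharir [9], Agarwal, Sharir and Shor [2], and Pettie [12], respectively,
$$\lambda_3(n)=\Theta(n\alpha(n)),\qquad \lambda_4(n)=\Theta(n2^{\alpha(n)}),\qquad \lambda_5(n)=\Theta(n\alpha(n)2^{\alpha(n)}).$$

These lower bounds are purely combinatorial. Wiernik and Sharir [16] realized $\Omega(n\alpha(n))$ with line segments, and Shor did so with quartics (see [1, 15]). To my knowledge, no superlinear lower bound was known for cubics, and nothing beyond $\Omega(n\alpha(n))$ was known for algebraic curves of any fixed degree. Agarwal and Sharir [1] single out the geometric realization of higher-order sequences, for instance by conics, as an open problem.

We also consider two Voronoi problems.

* For $n$ points moving in the plane with constant velocities, the number of changes in the Delaunay triangulation has a near-cubic upper bound [6, 7]. Rubin [13] proved $O(n^{2+\varepsilon})$ when all speeds are equal. The best known lower bound was $\Omega(n^2)$; see [13, 15].
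* The Euclidean Voronoi diagram of $n$ lines in $\mathbb R^3$ has complexity $O(n^{3+\varepsilon})$ [14]. The best known lower bound was $\Omega(n^2)$; see [3, 11].

### New results

**Theorem 1.** $E_3(n)=\Theta(n\alpha(n))$, $\;E_4(n)=\Theta(n2^{\alpha(n)})$, and $E_6(n)=\Omega(n4^{\alpha(n)})$.

**Theorem 2.**

1. There are $n$ points moving in the plane with constant velocities whose Delaunay triangulation undergoes $\Omega(n^2\alpha(n))$ edge flips. With constant accelerations there can be $\Omega(n^22^{\alpha(n)})$ flips.
2. There are $n$ lines in $\mathbb R^3$ whose Euclidean Voronoi diagram has $\Omega(n^2\alpha(n))$ vertices.

These examples can be taken in general position.

**Theorem 3.** Each of the following has worst-case complexity $\Theta(n2^{\alpha(n)})$, for objects in general position:

1. the intersection of $n$ filled ellipses;
2. the lower envelope of $n$ arcs of vertical parabolas, or of $n$ circular arcs;
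3. a single face in an arrangement of $n$ circular arcs.

All the upper bounds are known. The lower bounds are new.

### The idea

Long Davenport–Schinzel sequences are built by *shuffling*: each block of a global sequence is interleaved with a copy of a local sequence. Geometrically, a block is a fan of curves.

Nivasch's work on the zone of a circle [10] shows that a geometric shuffle depends on which *metric shapes* a fan can have. For chords of a parabola, the recursion forces some fan to be exponentially "wide". An intersecting-chords identity then shows that this fan cannot fit the local copy.

We make the attainable shapes the induction hypothesis. We show that for polynomials, all fans can simultaneously be given any prescribed shape, to any accuracy. The tool for duplicating a shape is the function $(x-a)(b-x)$, the gap between a parabola and a chord, which also underlies Nivasch's identity. For degrees three and four, the combinatorial recursions follow [9] and [2].

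The problems in Theorems 1 and 2 are not considered in [10]. As a by-product, Theorem 3 answers the question about parabolic segments listed at the end of that paper.

### Conventions

Put $\Phi_1(m)=2m$. For $k\ge2$ put $\Phi_k(0)=1$ and $\Phi_k(m)=\Phi_{k-1}(\Phi_k(m-1))$. Thus $\Phi_2(m)=2^m$, and $\Phi_k(m)$ is nondecreasing in both arguments. Let $\alpha(n)=\min\{k:\Phi_k(k)\ge n\}$. The other standard definitions differ from this one by $O(1)$.

A *switch* of a finite family of polynomials is a compact interval such that at each endpoint one polynomial is strictly lowest, and these two polynomials are different. Every switch contains a breakpoint, so it suffices to construct many disjoint switches.

## 2. Configurations

In Sections 2–4, fix
$$(s,d)\in\{(3,2),\ (4,2),\ (6,4)\}.$$
A polynomial $P$ is *free* if $\deg P\le d$. In that case $c(P)$ denotes its coefficient of $x^d$. A polynomial is *tailed* if it has degree exactly $s$ and positive leading coefficient.

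A *site* $B$ consists of a centre $x_B\in\mathbb R$, a sign $\sigma_B=\pm1$, and a base polynomial $\beta_B$ of degree less than $d$. When $s=3$ we require $\sigma_B=1$. The *local coordinate* at $B$ is $u=\sigma_B(x-x_B)$. A site acts on functions by
$$(BF)(x)=\beta_B(x)+F(\sigma_B(x-x_B)),\qquad (B^{-1}F)(u)=(F-\beta_B)(x_B+\sigma_Bu).$$
This action preserves inequalities at corresponding points. It also preserves being free, being tailed, and $c(\cdot)$. The composition $BA$ of two sites is the site with centre $x_B+\sigma_Bx_A$, sign $\sigma_B\sigma_A$ and base $B\beta_A$.

The following functions will reserve room for curves added later. For $\gamma\in\mathbb R$, let $g_\gamma(u)=\gamma u^d$ if $s\in\{4,6\}$. If $s=3$, let
$$g_\gamma(u)=\begin{cases}\gamma u^2,&u\ge0,\\ -e^{-\gamma}u^4,&u<0.\end{cases}$$
Comparing leading terms at $+\infty$ and $-\infty$ gives the next lemma.

**Lemma 4.** We have $F(u)\ge g_\gamma(u)$ for all sufficiently large $|u|$ in each of these cases:

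* $F$ is tailed;
* $F$ is free and $c(F)>\gamma$;
* $F=Ag_{\gamma'}$ for a site $A$ and some $\gamma'>\gamma$.

A *pattern* is a list $q=(q_1,\dots,q_m)$ of free polynomials. It is the prescribed shape of a fan.

**Definition.** Let $R\ge1$. A *$(q,\gamma,R)$-configuration* consists of a finite labelled family of free or tailed polynomials, called *curves*, a finite nonempty set of sites, and a finite set of *marked intervals*. The *window* of a site $B$ is $[x_B-R,x_B+R]$, and its *guard* is $Bg_\gamma$. Guards are not curves. We require:

* **(C1)** The windows and marked intervals are pairwise disjoint.
* **(C2)** Each site $B$ has $m$ different curves $P_{B,1},\dots,P_{B,m}$, its *members*, such that $|B^{-1}P_{B,i}-q_i|<1/R$ on $[-R,R]$. Every curve is a member of some site.
* **(C3)** We have $B^{-1}F>R$ on $[-R,R]$ whenever $F$ is a curve that is not a member of $B$, or the guard of a site other than $B$.
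* **(C4)** Each marked interval is a switch of the curves. At each of its endpoints, the lowest curve lies strictly below all guards.

The *multiplicity* of a curve is the number of sites of which it is a member. We write $N(X)$ and $M(X)$ for the numbers of sites and marked intervals of a configuration $X$. Marked intervals are used only when $s=3$.

A configuration remains valid when $R$ is decreased. Moreover, if $|\tilde q_i-q_i|<1/(2R)$ on $[-R,R]$ for all $i$, then every $(\tilde q,\gamma,2R)$-configuration is a $(q,\gamma,R)$-configuration. So when constructing configurations for all $R$, *we may first perturb the pattern slightly*.

**Lemma 5 (extension).** Let $q=(q_1,\dots,q_m)$ and $\gamma_0<c(q_m)<\gamma$. The following holds for all sufficiently large $R$. Given a $((q_1,\dots,q_{m-1}),\gamma_0,R)$-configuration, add the curve $Aq_m$ as a new member of each site $A$. The result is a $(q,\gamma,R)$-configuration. At $x_A$, the curve $Aq_m$ is strictly lowest among the added curves.

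*Proof.* By Lemma 4, we may take $R>q_m(0)$ so large that $q_m(u)\ge g_{\gamma_0}(u)$ and $g_\gamma(u)\ge g_{\gamma_0}(u)$ for $|u|\ge R$. Outside the window of $A$, both the new curve and the new guard of $A$ then lie on or above its old guard. This gives (C3) and (C4), while (C1) and (C2) are immediate. The last claim follows from (C3) and $R>q_m(0)$. ∎

Next we define the shuffle. Let $X$ be a configuration whose free curves are $Q=(Q_1,\dots,Q_f)$, and let $Y$ be a configuration with pattern $Q$. We place a copy of $X$ at each site of $Y$, letting the members of that site play the role of the free curves. Precisely, $X\bullet Y$ has:

* the sites $BA$, for all sites $A$ of $X$ and $B$ of $Y$;
* the curves of $Y$, and the curves $BP$ for all tailed curves $P$ of $X$ and sites $B$ of $Y$;
* the marked intervals of $Y$, and the intervals $x_B+\sigma_BJ$ for all marked intervals $J$ of $X$ and sites $B$ of $Y$.

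The members of $BA$ are obtained from those of $A$ by replacing each tailed $P$ with $BP$, and each $Q_j$ with $P_{B,j}$. Clearly
$$N(X\bullet Y)=N(X)N(Y),\qquad M(X\bullet Y)=M(X)N(Y)+M(Y).\tag{1}$$
The curve $BP$ has the same multiplicity as $P$. If every $Q_j$ has multiplicity $\mu$ in $X$, then the multiplicity of each curve of $Y$ is multiplied by $\mu$.

**Lemma 6 (shuffle).** Let $X$ be a $(q,\gamma,R)$-configuration with free curves $Q$, and let $\gamma'<\gamma$. There is $R'\ge R$ such that, for every $(Q,\gamma',R')$-configuration $Y$, the shuffle $X\bullet Y$ is a $(q,\gamma,R)$-configuration.

*Proof.* Choose $R'$ so large that:

1. All windows and marked intervals of $X$ lie in $[-R',R']$.
2. All tailed curves and guards of $X$ are at least $g_{\gamma'}$ outside $[-R',R']$.
3. The inequalities in (C2)–(C4) for $X$ survive if each $Q_j$ is changed by less than $1/R'$ on $[-R',R']$, and arbitrary functions exceeding $R'$ on $[-R',R']$ are added as further non-member curves or guards.

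Condition 2 is possible by Lemma 4. Condition 3 is possible because (C2)–(C4) are finitely many strict inequalities on compact sets. The choice of $R'$ does not depend on $Y$.

Condition 1, together with (C1) for $X$ and $Y$, gives (C1). Condition 2 gives:

$(*)$ Outside the window of a site $B$ of $Y$, all the new curves $BP$ and new guards $BAg_\gamma$ lie on or above the old guard $Bg_{\gamma'}$.

Fix a site $B$ of $Y$. Apply $B^{-1}$ to all curves and guards of $X\bullet Y$, and restrict to $[-R',R']$. The tailed curves and guards placed at $B$ become exactly those of $X$. Each member $P_{B,j}$ becomes a function within $1/R'$ of $Q_j$. Everything else exceeds $R'$, by $(*)$ and (C3) for $Y$. Condition 3 now gives (C2) and (C3) for the sites $BA$, and (C4) for the marked intervals placed at $B$.

Finally, the marked intervals of $Y$ lie outside all windows of $Y$. They still satisfy (C4), by $(*)$. ∎

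## 3. Duplicating a fan

**Lemma 7.** Let $Q=(Q_1,\dots,Q_f)$ be a pattern with $c(Q_j)=c<\gamma$ for all $j$. If $s=3$, assume also that $f$ is even and that each $Q_j$ is strictly lowest in $Q$ at some point. For every $R\ge1$ there is a $(Q,\gamma,R)$-configuration whose curves $P$ are all free with $c(P)<\gamma$, and which has these parameters:

| $s$ | sites | curves | multiplicity of each curve | marked intervals |
|---|---|---|---|---|
| 3 | $1$ | $f$ | $1$ | $f/2$ |
| 4 | $2$ | $f$ | $2$ | $0$ |
| 6 | $2f$ | $f^2$ | $2$ | $0$ |

*Proof.* **Case $s=4$.** Write $Q_j(u)=cu^2+a_ju+b_j$, and let $L$ be large. Take one site with centre $0$ and sign $+1$, and one with centre $L$ and sign $-1$. Give each the base $\beta_B(x)=cx^2-c(x-x_B)^2$. The curves are
$$P_j(x)=cx^2+a_j\frac{x(L-x)}{L}+b_j.$$
At both sites, $B^{-1}P_j=Q_j-a_ju^2/L$. Applying $B^{-1}$ to the guard of the other site gives $(\gamma-c)(L-u)^2+cu^2$. As $L\to\infty$, the first expression tends to $Q_j$ and the second to $+\infty$, uniformly on $[-R,R]$. Also $c(P_j)=c-a_j/L\to c$. So every large $L$ works.

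**Case $s=3$.** Use the same curves, but keep only the site at $0$. Choose $u_1<\dots<u_f$ at which $f$ different polynomials of $Q$ are strictly lowest. At $x=L-u_i$, as $L\to\infty$,
$$P_j(x)-cx^2\to Q_j(u_i)-cu_i^2,\qquad g_\gamma(x)-cx^2=(\gamma-c)x^2\to\infty.$$
For large $L$ we may therefore mark the intervals $[L-u_{2i},L-u_{2i-1}]$, for $1\le i\le f/2$.

**Case $s=6$.** Write $Q_j(u)=cu^4+a_ju^3+b_ju^2+e_j(u)$, with $e_j$ affine. After perturbing the pattern, assume that the $a_j$ are distinct. Let $T\to\infty$, with $Q,\gamma,R$ fixed.

For each $i$, take a left site with centre $l_i=-Ta_i$ and sign $+1$, and a right site with centre $r_i=T^2+Ta_i$ and sign $-1$. In terms of its own local coordinate $u$, each of these two sites has base
$$cx^4-cu^4+\rho_i(u),\qquad\text{where}\quad \rho_i(u)=(T^3/2+b_i)u^2+(a_i-T)u^3.$$
The base has degree at most three, and (C1) holds for large $T$.

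For $1\le i,j\le f$, put $L_{ij}=r_j-l_i=T^2+T(a_i+a_j)$ and
$$P_{ij}(x)=cx^4+(T^3/2+b_i+b_j)\left(\frac{(x-l_i)(r_j-x)}{L_{ij}}\right)^2+h_{ij}(x).$$
Here $h_{ij}$ is the cubic Hermite interpolant that agrees to first order with $e_j(x-l_i)$ at $l_i$, and with $e_i(r_j-x)$ at $r_j$. In either local coordinate, $h_{ij}$ is the prescribed affine function plus $O(T^{-2})u^2+O(T^{-4})u^3$. Note that $c(P_{ij})=c+O(1/T)<\gamma$.

In either of these two local coordinates, the middle term of $P_{ij}$ equals
$$(T^3/2+b_i+b_j)\left(u^2-\frac{2u^3}{L_{ij}}+\frac{u^4}{L_{ij}^2}\right).$$
Since $T^3/L_{ij}=T-a_i-a_j+O(1/T)$, on $[-R,R]$ this is
$$(T^3/2+b_i+b_j)u^2+(a_i+a_j-T)u^3+O(1/T).$$
Hence $B^{-1}P_{ij}\to Q_j$ at left site $i$, and $B^{-1}P_{ij}\to Q_i$ at right site $j$. Making $P_{ij}$ a member of these two sites gives (C2).

To check (C3), subtract $cx^4$ from all curves, bases and guards. The resulting picture is symmetric under $x\mapsto T^2-x$. Each base is $O(T^3)$ on its own window, and the guard of left site $i$ is $(\gamma-c)u^4+\rho_i(u)$, with $u=x-l_i$.

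On the window of a left site $i'\ne i$ we have $u=T(a_i-a_{i'})+O(1)$. There, this guard and all the curves $P_{ij}$ have value
$$(1/2+o(1))(a_i-a_{i'})^2\,T^5.$$
On the window of any right site we have $u=T^2+O(T)$, so this guard has value $(\gamma-c)T^8+O(T^7)$. Both values exceed the base by more than $R$ for large $T$. Symmetry gives the remaining cases. ∎

## 4. Every pattern is attainable

**Proposition 8.** Let $k,m\ge0$ and $R\ge1$. Let $q$ be a pattern of length $m$ with $c(q_i)<\gamma$ for all $i$. There is a $(q,\gamma,R)$-configuration, all of whose curves are tailed, with $N\le\Phi_{k+2}(3m+3)$ sites and the following properties.

* If $s\in\{4,6\}$, every curve has multiplicity $2^k$.
* If $s=3$, every curve has multiplicity $1$, there are $kmN/2$ marked intervals, and $N$ is even when $k\ge1$.

*Proof.* We use induction on $k$, and for fixed $k$ on $m$, proving the statement for all $q,\gamma,R$ at once.

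**The case $k=0$.** Take one site, with centre $0$, sign $+1$ and base $0$. Its members are $q_i(x)+\tau x^s$, where $0<\tau<R^{-s-1}$.

**The case $k\ge1$, $m=0$.** Take no curves and two sites of sign $+1$. One has centre $-2R$ and base $Kx$, and the other has centre $2R$ and base $-Kx$. On either window, the other site's base exceeds the window's own base by at least $2KR$. So (C3) holds for large $K$.

**The inductive step.** Let $k,m\ge1$. After perturbing and reordering the pattern, assume $c(q_1)<\dots<c(q_m)$. Choose $\gamma_0,\gamma'$ with
$$c(q_i)<\gamma_0\quad(i<m),\qquad \gamma_0<c(q_m)<\gamma'<\gamma.$$
Make the following choices, in order.

1. Apply the case $(k,m-1)$ to $(q_1,\dots,q_{m-1})$ and $\gamma_0$, with a sufficiently large $R_0\ge R$. Extend the result by Lemma 5 and decrease $R_0$ to $R$. This gives a $(q,\gamma,R)$-configuration $X$ with $f\le\Phi_{k+2}(3m)$ sites. Its free curves $Q_1,\dots,Q_f$ have multiplicity $1$ and satisfy $c(Q_j)=c(q_m)$. Each is somewhere strictly lowest among them, and $f$ is even if $s=3$.
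2. By Lemma 7, take a $(Q,\gamma',R')$-configuration $Y$, where $R'$ is supplied by Lemma 6 for $X$. Then $X\bullet Y$ is a $(q,\gamma,R)$-configuration. Its free curves are the curves of $Y$. They form a pattern $Q'$ of length at most $f^2$, and each has $c(\cdot)<\gamma'$.
3. By the case $k-1$, take a $(Q',\gamma',R'')$-configuration $Z$, where $R''$ is supplied by Lemma 6 for $X\bullet Y$.

Then $(X\bullet Y)\bullet Z$ is a $(q,\gamma,R)$-configuration. Its curves are the curves of $Z$ and copies of the tailed curves of $X$, so all are tailed.

If $s\in\{4,6\}$, the copied curves keep their multiplicity $2^k$, and the curves of $Z$ get multiplicity $2\cdot2^{k-1}$.

If $s=3$, all multiplicities remain $1$, and $N=fN(Z)$ is even. By (1), the number of marked intervals is
$$\left(\frac{k(m-1)f}{2}+\frac f2\right)N(Z)+\frac{(k-1)fN(Z)}2=\frac{kmN}{2}.$$

It remains to bound $N$. Put $h=\Phi_{k+1}$ and $y=\Phi_{k+2}(3m)$. Then $h(t)\ge2^t$ and $y\ge\max(f,16)$, so $3f^2+3\le h(y)$. With $z=h(h(y))$, in all three cases
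$$N\le 2f^2\,h(3f^2+3)\le z^2\le h(z)=\Phi_{k+2}(3m+3).\qquad∎$$

## 5. Proof of Theorem 1

The upper bounds follow from $E_s(n)<\lambda_s(n)$. For the lower bounds, we first construct one family for each $k\ge1$.

**Cubics.** Apply Proposition 8 with $s=3$, $q=(u,-u)$, $\gamma=1$ and $R=10$. We get $\nu=2N\le\Phi_{k+2}(10)$ cubics with $k\nu/2$ disjoint switches.

**Quartics.** Use the same parameters with $s=4$. We get $\nu\le2N\le\Phi_{k+2}(10)$ quartics, and counting memberships gives $2N=2^k\nu$. By (C2) and (C3), every interval $[x_B-1,x_B+1]$ is a switch. So there are $2^{k-1}\nu$ disjoint switches.

**Sextics.** Use the family of quartics just constructed as the pattern for $s=6$. It has length $m\le\Phi_{k+2}(10)$ and $2^{k-1}m$ disjoint switches. Take $\gamma$ larger than all its leading coefficients. For large $R$, (C2) and (C3) reproduce all these switches in every window. The number $\nu$ of sextics satisfies $2^k\nu=mN$, so there are $2^{k-1}mN=4^k\nu/2$ disjoint switches. Since $3m+4\le\Phi_{k+3}(11)$,
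$$\nu\le m\,\Phi_{k+2}(3m+3)\le\Phi_{k+2}(3m+4)\le\Phi_{k+3}(12).$$

**Arbitrary $n$.** For large $n$, put $k=\alpha(n)-4\ge9$. In all three cases,
$$\nu\le\Phi_{k+3}(12)\le\Phi_{k+3}(k+3)<n.$$
Rescale $x$ so that all the switches lie in $[-1,1]$. For each curve $P$ and each $1\le j\le\lfloor n/\nu\rfloor$, take the polynomial
$$P(x-3j)+K(x-3j)^2.$$
On $[3j-1,3j+1]$, the added term is at most $K$ for copy $j$ and at least $4K$ for every other copy. For large $K$, all switches of all copies therefore survive. The copies contain at least $n/2$ polynomials, and we pad the family to size $n$ with large constants.

The three families have at least $kn/4$, $2^kn/4$ and $4^kn/4$ breakpoints, respectively. ∎

## 6. Proof of Theorem 2

Consider finitely many $C^1$ functions on an open subset of $\mathbb R^r$. Call a point a *simple vertex* if exactly $r+1$ of the functions attain the minimum there, and the $r$ differences between one of them and the others have linearly independent gradients. By the inverse function theorem, any finite set of simple vertices survives a perturbation that is sufficiently small in $C^1$ near those points. Simple vertices are unchanged by adding a common function, or multiplying by a common positive function.

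By Theorem 1, take cubics $P_1(t),\dots,P_n(t)$ with $V=\Omega(n\alpha(n))$ disjoint switches in $(1,2)$. For constant accelerations, take quartics and $V=\Omega(n2^{\alpha(n)})$ instead. Add small generic constants, so that no three graphs meet and no two are tangent. Each switch then contains a simple vertex.

### Encoding polynomials as motions

For $P(t)=p_0+p_1t+\dots+p_4t^4$, define
$$\xi(t)=\tfrac12\big(p_1+p_3+(p_0+p_2+p_4)t\big),\qquad \eta(t)=-p_0+p_3t+p_4t^2.$$
Expanding shows that
$$2t\,\xi(t)+(t^2-1)\,\eta(t)=P(t).\tag{2}$$
Let $\xi_i,\eta_i$ correspond to $P_i$. For small $\varepsilon>0$, take the $2n+1$ points
$$r_i(t)=(x_i(t),y_i(t))=(1+\varepsilon\xi_i(t),\ t+\varepsilon\eta_i(t))\qquad(1\le i\le n),$$
$$z_j=(b_j,0),\quad b_j=j\varepsilon^2\qquad(0\le j\le n).$$
For cubics, all velocities are constant. For quartics, all accelerations are constant. Also $y_i>0$ on $[1,2]$.

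As in [7], we parametrize the circles through a fixed pair of points. The circle through $z_{j-1}$, $z_j$ and $r_i(t)$ has equation
$$(x-b_{j-1})(x-b_j)+y^2-H_{ji}(t)\,y=0,\qquad H_{ji}=y_i+\frac{(x_i-b_{j-1})(x_i-b_j)}{y_i}.$$
All other stationary points lie strictly outside it. The power of $r_{i'}$ with respect to it is
$$y_{i'}\,(H_{ji'}-H_{ji}).\tag{3}$$
Expanding in $\varepsilon$ and using (2), we obtain
$$H_{ji}(t)=t+\frac1t+\frac{\varepsilon}{t^2}P_i(t)+O(\varepsilon^2)\qquad\text{in }C^1[1,2].$$
Thus $t^2(H_{ji}-t-1/t)/\varepsilon\to P_i$ in $C^1[1,2]$. Fix $\varepsilon$ so small that, for each $j=1,\dots,n$, the family $(H_{ji})_i$ has at least $V$ simple vertices.

### Delaunay flips

Consider one such vertex $t_0$, with minimizers $i$ and $i'$. At time $t_0$ the points $z_{j-1},z_j,r_i,r_{i'}$ lie on a circle, and by (3) all other points lie strictly outside it. The power (3) has a simple zero at $t_0$. Hence the Delaunay diagonal of this quadrilateral flips. There are at least $nV$ such events.

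We check that they are stable. For each of the $2n+1$ points $a$, put
$$D_a(p,t)=|p-a(t)|^2,\qquad(p,t)\in\mathbb R^2\times\mathbb R.$$
Let $p(t)$ be the circumcentre of $z_{j-1},z_j,r_i(t)$. The two differences $D_{z_{j-1}}-D_{r_i}$ and $D_{z_j}-D_{r_i}$ vanish along the curve $(p(t),t)$. Their gradients are independent, because the three points are not collinear. Along the same curve, $D_{r_{i'}}-D_{r_i}$ equals (3), so it has nonzero derivative at $t_0$.

Therefore $(p(t_0),t_0)$ is a simple vertex of $(D_a)_a$. These $nV$ vertices are distinct, since a vertex determines both $t_0$ and, through its nearest stationary points, $j$. The vertices and their flips survive a small perturbation of the trajectories into general position. This proves part 1.

### Lines in space

Take the example with constant velocities, and let $v_a$ be the velocity of $a$. For $K>0$, consider the lines
$$\ell_a=\{(a(t),Kt):t\in\mathbb R\}\subset\mathbb R^3.$$
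Orthogonal projection onto the direction $(v_a,K)$ gives
$$\operatorname{dist}\big((p,Kt),\ell_a\big)^2=D_a(p,t)-\frac{\langle p-a(t),v_a\rangle^2}{|v_a|^2+K^2}.$$
As $K\to\infty$, these functions of $(p,t)$ converge to $D_a$ in $C^1$ on compact sets. For large $K$, all $nV$ simple vertices survive. Each gives a vertex of the Euclidean Voronoi diagram of the $2n+1$ lines, and they again survive a perturbation into general position. This proves part 2. For an even number of objects, add one distant point or line. ∎

## 7. Proof of Theorem 3

**Upper bounds.** In polar coordinates about a common interior point, the boundary of an intersection of ellipses is a lower envelope of functions that pairwise agree at most four times. For $n$ arcs that pairwise meet at most twice, both the lower envelope [15] and any single face [8] have complexity $O(\lambda_4(n))$. So all the quantities are $O(n2^{\alpha(n)})$.

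**Ellipses.** Given $P=\sum_{i=0}^4p_ix^i$ with $p_4>0$, consider the conic
$$y=x^2+\varepsilon\,(p_0+p_1x+p_2x^2+p_3xy+p_4y^2).$$
For small $\varepsilon>0$ its quadratic part is positive definite, and it is an ellipse. Over any fixed compact interval, its lower branch is $x^2+\varepsilon P(x)+O(\varepsilon^2)$, and its upper branch tends to $+\infty$.

Apply this to $Kx^4-P_i$, where the $P_i$ are the quartics of Theorem 1 and $K$ is large. Every switch gives a vertex of the intersection of the filled ellipses. Using $Kx^4+P_i$ instead gives $n$ ellipses whose lower envelope has $\Omega(n2^{\alpha(n)})$ breakpoints.

**Parabolic arcs.** For $s=4$, the construction in Proposition 8 has one more property. Every curve can be written as
$$p(x)+\tau(x-x_0)^4,\qquad \deg p\le2,\quad\tau>0,$$
where $\tau(x-x_0)^4<1/R$ on the windows of all sites of which it is a member.

This holds for $k=0$. It is preserved when $R$ is decreased, and when a curve is copied together with its sites. It is also preserved for the curves of $Z$ in the inductive step, because $R''\ge R$ and their new windows lie inside their old ones. By convexity, the inequality holds on the convex hull $I$ of the curve's windows.

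Take the $\nu$ quartics of Section 5, where $R=10$, and replace each by the arc $p|_I$. Values change by less than $1/10$. On each interval $[x_B-1,x_B+1]$, the two members of $B$ therefore still cross, below all other arcs defined there. This gives $2^{k-1}\nu$ breakpoints. Taking $k=\alpha(n)-4$ and $\lfloor n/\nu\rfloor$ horizontally disjoint translates gives $\Omega(n2^{\alpha(n)})$.

**Circular arcs.** Add a common multiple of $x^2$, so that every arc $p=ax^2+bx+c$ has $a>0$. Replace it by the lower arc, over the same interval, of the circle
$$y=\varepsilon\big(a(x^2+y^2)+bx+c\big).$$
On this arc, $y/\varepsilon\to p(x)$ uniformly as $\varepsilon\to0$. So the crossings just found survive, and each is a vertex of both the lower envelope and the unbounded face. In all these constructions the crossings also survive a perturbation into general position. ∎

## 8. What remains open

Theorem 1 determines $E_5(n)$ only up to a factor of $\alpha(n)$. For $s\ge6$, a larger gap remains between our lower bound and $\lambda_s(n)$.

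Theorem 2 rules out quadratic upper bounds for both Voronoi problems, but it is consistent with the conjectured near-quadratic ones. By adding a large common velocity and rescaling time, all speeds in the constant-velocity example can be placed in $[1,1+\delta]$, for any $\delta>0$. Our proof does not give exactly equal speeds.
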